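\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand\themthm{\Alph{mthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\met}{\langle\cdot,\cdot\rangle}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frs}{\mathfrak{s}}
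\newcommand{\frr}{\mathfrak{r}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\sltwo}{\mathfrak{sl}_2}

\begin{document}

\title[Local freeness of affine actions]{Local freeness of semisimple actions preserving a connection and a volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 57S20; Secondary 53C05, 53C50, 37C85}

\begin{abstract}
Let $G$ be a connected semisimple Lie group without compact factors that
acts almost effectively on a compact manifold, preserving an affine
connection and a volume. We show that every stabilizer is discrete.
This proves the local freeness conjecture of D'Ambra and Gromov for all
actions that preserve a connection. We obtain the same conclusion for
isometric actions on pseudo-Riemannian manifolds of finite volume, compact
or not. Neither a dense orbit nor geodesic completeness is assumed.
For an arbitrary connected group, we find in both settings that all
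stabilizer subalgebras lie in the amenable radical.
To prepare these results, we show that the flow of the semisimple element
in an $\sltwo$-triple of affine vector fields is linear on an invariant
neighborhood of the zeros of a nilpotent element.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction and main results}
\label{sec:intro}

This article is concerned with the stabilizers of volume-preserving
actions of non-compact simple Lie groups. D'Ambra and Gromov \cite{DG}
conjectured that a smooth faithful action of this kind on a compact
manifold is \emph{locally free}, that is, every point has a discrete
stabilizer (see also \cite[Section 1.4]{BFM}). For an action that
preserves a connection, Zimmer's application of the Borel density theorem
\cite{zimmer} gives discrete stabilizers on an open dense set of full
measure. The problem is to show that the complement of this set is empty.

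This has been done under additional hypotheses.
Gromov \cite{gromov} settled the case of Lorentzian manifolds.
Szaro \cite{szaro} proved local freeness for isometric actions on
pseudo-Riemannian manifolds of finite volume if there is a dense orbit, and
also if the manifold is compact and geodesically complete.
Zeghib \cite{zeghib1} treated further cases, among them that of split
groups not locally isomorphic to $\SL_2(\RR)$. These results are surveyed
by Quiroga-Barranco \cite[Section 2]{quiroga}. Bader, Frances and Melnick
\cite{BFM} have related results for Cartan geometries.

We prove the conjecture for every action that preserves a connection.
It is natural to allow any connected Lie group $G$. Write its Lie algebra as
\begin{equation}
\frg=(\frk\times\frs)\ltimes\frr,
\label{eq:levi}
\end{equation}
with $\frr$ the solvable radical, and with $\frk$ and $\frs$ the sums of the
compact and of the non-compact simple ideals of a Levi subalgebra.
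The ideal $\frk\ltimes\frr$ is the \emph{amenable radical} of $\frg$.
Let $\frg_p$ denote the Lie algebra of the stabilizer of a point $p$.

\begin{mthm}\label{mthm:affine}
Let $M$ be a compact connected manifold, and let $G$ be a connected Lie
group that acts almost effectively on $M$, preserving an affine connection
and a finite volume. Then:
\begin{enumerate}
\item
$\frg_p\subseteq\frk\ltimes\frr$ for every $p\in M$.
\item
If $G$ is semisimple without compact factors, the action is locally free.
\end{enumerate}
\end{mthm}

The volume need not be parallel, and its density need only be measurable.
Theorem \ref{mthm:affine} restricts the topology of $M$. For instance, if
the Euler characteristic of $M$ is non-zero, then $G$ has a compact Levi
factor (Corollary \ref{cor:topology}).

If the connection and the volume come from a metric, compactness can be
dropped. This removes the dense orbit from Szaro's theorem:

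\begin{mthm}\label{mthm:metric}
Let $M$ be a connected pseudo-Riemannian manifold of finite volume, and let
$G$ be a connected Lie group that acts almost effectively and isometrically
on $M$. Then:
\begin{enumerate}
\item
$\frg_p\subseteq\frk\ltimes\frr$ for every $p\in M$.
\item
If $G$ is semisimple without compact factors, the action is locally free.
\end{enumerate}
\end{mthm}

For transitive actions, a sharper form of part (1) is due to Baues, Globke
and Zeghib \cite[Corollary C]{BGZ1}.

In Sections \ref{sec:compact} and \ref{sec:metric} we reduce both theorems
to a statement about three vector fields. By an \emph{$\sltwo$-triple} in a
Lie algebra we mean a triple $(X,H,Y)$ of non-zero elements with
\[
[H,X]=2X,\qquad [H,Y]=-2Y,\qquad [X,Y]=H.
\]

\begin{mthm}\label{mthm:triple}
Let $(X,H,Y)$ be an $\sltwo$-triple of vector fields on a connected manifold
$M$ with an affine connection. Suppose that $X$ and $H$ are affine, and that
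$H$ is complete and its flow preserves a finite volume.
Then $X$ has no zeros.
\end{mthm}

Theorem \ref{mthm:triple} is proved in Section \ref{sec:triples}.
The difficulty is that the zeros of $X$ form a null set, to which
Poincar\'e recurrence does not apply, and that nearby orbits may travel far
away before they return. We overcome this with the vector field
$\nabla_XY$. It need not be affine, but it commutes with $H$ and vanishes
where $X$ does. After a polynomial correction it becomes Euler-like in the
sense of Bursztyn, Lima and Meinrenken \cite{BLM}. It then linearizes the
flow of $H$ for all times, on an invariant open set. This allows us to
transfer recurrence to the zero set.

Our methods need the connection, and we make no claim about the conjecture
for actions that do not preserve one.

\subsection*{Notations and conventions}

Manifolds are second countable and have no boundary. Manifolds, actions,
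connections and vector fields are of class $C^\infty$. A diffeomorphism that
preserves a connection also preserves its torsion-free part, so we always
assume that $\nabla$ is torsion-free.

A Borel measure on a manifold is \emph{absolutely continuous} if it is
absolutely continuous with respect to Lebesgue measure in every chart.
A \emph{volume} is an absolutely continuous measure that is positive on
all non-empty open sets.

An action of $G$ on $M$ is \emph{almost effective} if its kernel is discrete.
In this case we identify $\frg$ with a Lie algebra of vector fields by
$U_p=\frac{d}{dt}\big|_{t=0}\exp(-tU)p$. Then
$\frg_p=\{U\in\frg\mid U_p=0\}$ and $\frg_{gp}=\Ad(g)\frg_p$.

For $\frg$ as in \eqref{eq:levi}, we let $\frn$ be the nilpotent ideal
$[\frg,\frr]$, and put $\frn^1=\frn$ and $\frn^{i+1}=[\frn,\frn^i]$. These
are ideals of $\frg$, and
\begin{equation}
e^{\ad V}U\equiv U-[U,V] \pmod{\frn^{i+1}}
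\quad\text{for all } U\in\frg,\ V\in\frn^i.
\label{eq:conj}
\end{equation}


\section{Affine and Euler-like vector fields}
\label{sec:fields}

\subsection{Zeros of affine vector fields}

Let $M$ be a connected manifold with a connection $\nabla$. For any vector
field $U$, define an endomorphism field $A_U$ by
\[
A_Uv=-\nabla_vU.
\]
A vector field $X$ is \emph{affine} if its local flow preserves $\nabla$.
The following facts are standard.

\begin{lem}\label{lem:zeros}
Let $X\neq0$ be an affine vector field, and suppose $X_z=0$. Then:
\begin{enumerate}
\item
For every vector field $U$, the identities
\[
[X,U]=A_XU,\qquad A_{[X,U]}=[A_X,A_U]
\]
hold at the point $z$.
\item
$A_X\neq0$ at $z$.
\item
The component $Z$ of $z$ in the zero set of $X$ is a closed embedded
submanifold of positive codimension, with $T_zZ=\ker A_X$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\nabla$ is torsion-free, $[X,U]=\nabla_XU+A_XU$, and the first term
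vanishes at $z$. It follows that the Lie derivative along $X$ of an
endomorphism field $T$ equals $[A_X,T]$ at $z$. As $X$ is affine, the Lie
derivative of $A_U$ along $X$ is $A_{[X,U]}$. This gives (1).

The local flow of $X$ fixes $z$ and maps geodesics to geodesics. So in
normal coordinates at $z$, the field $X$ is the linear field
$v\mapsto-A_Xv$. In particular, the set on which both $X$ and $A_X$ vanish
is open. It is also closed, and it is not all of $M$, hence it is empty.
Now (2) and (3) follow.
\end{proof}

\subsection{Euler-like vector fields}

Let $Z\subset M$ be a closed embedded submanifold with normal bundle
$\nu=TM|_Z/TZ$. If a vector field $W$ vanishes on $Z$, its derivative at
$z\in Z$ is an endomorphism of $T_zM$ that vanishes on $T_zZ$. We call $W$
\emph{Euler-like along $Z$} if the induced endomorphism of $\nu_z$ is the
identity for all $z\in Z$. In contrast to \cite{BLM}, we do not require $W$
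to be complete.

\begin{lem}[\mbox{\cite[Lemma 2.4]{BLM}}]\label{lem:BLM}
Let $W$ be Euler-like along $Z$. Then there is an open embedding
$\iota:\nu\to M$ that restricts to the identity of $Z$, induces the identity
on the normal bundle, and is such that $\iota^*W$ agrees with the fiberwise
Euler vector field of $\nu$ near the zero section.
\end{lem}

The next statement is the version of \cite[Proposition 2.7]{BLM} for
incomplete fields, and its proof is the same.

\begin{prop}\label{prop:basin}
Let $W$ be Euler-like along $Z$. Then there exist an open neighborhood $B$
of $Z$ and an open embedding $\Phi:B\to\nu$ with the following property.
If $\varphi$ is a diffeomorphism of $M$ that preserves $Z$ and $W$, and $L$
is the automorphism of $\nu$ induced by $d\varphi$, then
\[
\varphi(B)=B\quad\text{and}\quad \Phi\circ\varphi=L\circ\Phi.
\]
\end{prop}
\begin{proof}
Let $\psi^s$ be the local flow of $W$. Let $B$ be the set of all $p\in M$
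for which $\psi^{-s}(p)$ is defined for all $s\geq0$ and converges to a point
of $Z$ as $s\to\infty$.

Take $\iota$ as in Lemma \ref{lem:BLM}, and choose a fiberwise star-shaped
open neighborhood $D$ of the zero section on which $\iota^*W$ is the Euler
field. Then $\psi^{-s}(\iota(v))=\iota(e^{-s}v)$ for $v\in D$ and $s\geq 0$.
So $p\in B$ if and only if $\psi^{-s}(p)$ is defined and lies in $\iota(D)$
for some $s\geq0$. Hence $B$ is open, and
\[
\Phi(p)=e^{s}\,\iota^{-1}(\psi^{-s}(p))
\]
does not depend on the choice of such an $s$. This formula shows that $\Phi$
is an injective local diffeomorphism.

For small $r>0$, the curve $r\mapsto\psi^{\log r}(p)$ equals
$r\mapsto\iota(r\Phi(p))$. It therefore extends smoothly to $r=0$, and
$\Phi(p)$ is the class in $\nu$ of its velocity at $r=0$. Thus $B$ and
$\Phi$ are determined by $Z$ and $W$ alone, which gives the equivariance.
\end{proof}


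\section{Triples of vector fields with a finite invariant volume}
\label{sec:triples}

In this section we prove Theorem \ref{mthm:triple}. The proof has an
algebraic, a geometric and a dynamical step.

\subsection{An algebraic lemma}

The computation below is the classical one from the proof of the
Jacobson--Morozov theorem. Only two of the three relations of an
$\sltwo$-triple are assumed. In our application, the third one may fail
because of curvature.

\begin{lem}\label{lem:algebra}
Let $a\neq0$, $b$, $c$ be endomorphisms of a real vector space $E$ of
dimension $n$, such that $[c,a]=2a$ and $[a,b]=c$. Then $c$ and $ba$
preserve $\ker a$, and:
\begin{enumerate}
\item
The trace of $c$ on $E/\ker a$ is negative.
\item
All eigenvalues of $ba$ on $E/\ker a$ belong to $\{1,2,\ldots,n^2\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may complexify $E$. From $[c,a^k]=2ka^k$ we see that $a$ is nilpotent and
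that $c$ preserves the subspaces
\[
N_k=\ker a\cap\im a^k,\qquad \ker a=N_0\supseteq N_1\supseteq\cdots\supseteq N_n=0.
\]
Moreover, for $k\geq1$,
\begin{equation}
[a^k,b]=\sum_{i=0}^{k-1}a^i\,c\,a^{k-1-i}=k(c-k+1)a^{k-1}.
\label{eq:powers}
\end{equation}
Let $w=a^kv\in N_k$. Then $a^{k+1}v=0$, so \eqref{eq:powers} gives
$(k+1)(c-k)w=a^{k+1}bv$. Hence $c$ acts on $N_k/N_{k+1}$ as the scalar $k$.
It follows that every eigenvalue of $c$ on $N_k$ is an integer $j$ with
$k\leq j<n$.

As $a$ is nilpotent and non-zero, $N_1\neq0$. So the trace of $c$ on
$\ker a$ is positive. Its trace on $E$ is zero, since $c$ is a commutator.
This proves (1).

For (2), suppose $bav-\lambda v\in\ker a$ and $w=av\neq0$. Then
$abw=\lambda w$. Let $k\geq1$ be minimal with $a^kw=0$. Then
$w'=a^{k-1}w=a^kv$ is a non-zero element of $N_k$, and by \eqref{eq:powers},
\[
\lambda w'=a^kbw=[a^k,b]w=k(c-k+1)w'.
\]
So $w'$ is an eigenvector of $c$, and $\lambda=k(j-k+1)$ for an integer $j$
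with $1\leq k\leq j<n$.
\end{proof}

\subsection{An invariant Euler-like vector field}

Let $(X,H,Y)$ be an $\sltwo$-triple of vector fields on a connected manifold
$M$ of dimension $n$, with $X$ and $H$ affine and $H$ complete. The flow
$\varphi^t$ of $H$ satisfies
\begin{equation}
d\varphi^t(X_p)=e^{-2t}X_{\varphi^t(p)},\qquad
d\varphi^t(Y_p)=e^{2t}Y_{\varphi^t(p)}.
\label{eq:weights}
\end{equation}
Suppose that $X$ has a zero, and let $Z$ be a component of its zero set.
By \eqref{eq:weights}, the flow $\varphi^t$ preserves the zero set of $X$,
and hence it preserves $Z$. By Lemma \ref{lem:zeros}, at every $z\in Z$ we have
\begin{equation}
A_X\neq0,\quad [A_H,A_X]=2A_X,\quad [A_X,A_Y]=A_H,\quad
\nu_z=T_zM/\ker A_X.
\label{eq:atzero}
\end{equation}
So Lemma \ref{lem:algebra} applies to $a=A_X$, $b=A_Y$, $c=A_H$.

\begin{prop}\label{prop:euler}
There exists a vector field $W$ on $M$ that is Euler-like along $Z$ and
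invariant under $\varphi^t$ for all $t\in\RR$.
\end{prop}
\begin{proof}
Define a real polynomial $Q$ by
\[
1-sQ(s)=\prod_{m=1}^{n^2}\Bigl(1-\frac{s}{m}\Bigr)^n,
\]
and put
\[
T=A_YA_X,\qquad W=Q(T)\,\nabla_XY=-Q(T)A_YX.
\]
Both $T$ and $\nabla_XY$ are built from the connection and are bilinear over
$\RR$ in $X$ and $Y$. Since $\varphi^t$ preserves the connection, and the two
factors in \eqref{eq:weights} cancel, they are invariant under $\varphi^t$.
Hence so is $W$.

Let $z\in Z$ and $v\in T_zM$. As $X_z=0$, we have $W_z=0$ and
\[
\nabla_vW=-Q(T)A_Y\nabla_vX=Q(T)Tv.
\]
By part (2) of Lemma \ref{lem:algebra}, the characteristic polynomial of $T$
on $\nu_z$ divides $1-sQ(s)$. Therefore $Q(T)T$ induces the identity on $\nu_z$.
\end{proof}

\begin{example}
On $\RR^2$ with its flat connection, take $X=x\partial_y$,
$H=x\partial_x-y\partial_y$ and $Y=y\partial_x$. Then $Z$ is the line $x=0$,
and $W=\nabla_XY=x\partial_x$.
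\end{example}

\subsection{Recurrence in the normal bundle}

\begin{lem}\label{lem:recurrence}
Let $L$ be an automorphism of a vector bundle $\pi:\nu\to Z$ of rank
$k\geq 1$, covering a diffeomorphism $\varphi$ of $Z$. Suppose $L$ preserves
a non-zero, finite, absolutely continuous measure $m$ on the total space
$\nu$. Then there exist $z\in Z$ and integers $t_j\to\infty$ such that
\[
L^{t_j}v\to v\quad\text{for all } v\in\nu_z.
\]
\end{lem}
\begin{proof}
The measure $\bar m=\pi_*m$ is invariant under $\varphi$. Disintegrate
$m=\int m_z\,d\bar m(z)$ into probability measures $m_z$ on the fibers.
By uniqueness of the disintegration, $L_*m_z=m_{\varphi(z)}$ for
$\bar m$-almost all $z$. By Fubini's theorem in local trivializations, $m_z$
is absolutely continuous on $\nu_z$ for $\bar m$-almost all $z$.

Consider the finite measure $\int m_z^{\otimes k}\,d\bar m(z)$ on the Whitney
sum of $k$ copies of $\nu$. It is invariant under the diagonal action of $L$.
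The linearly dependent $k$-tuples in a fiber form a Lebesgue null set, so
almost every point is a basis of a fiber. By the Poincar\'e recurrence
theorem, there exist a basis $v_1,\ldots,v_k$ of some $\nu_z$ and integers
$t_j\to\infty$ with $L^{t_j}v_i\to v_i$ for all $i$. The claim follows by
linearity.
\end{proof}

\begin{thmC}
Let $(X,H,Y)$ be an $\sltwo$-triple of vector fields on a connected manifold
$M$ with an affine connection. Suppose that $X$ and $H$ are affine, and that
$H$ is complete and its flow preserves a finite volume.
Then $X$ has no zeros.
\end{thmC}
\begin{proof}
Suppose that $Z$ is a component of the zero set of $X$. Let $L^t$ be the
flow induced by $d\varphi^t$ on the normal bundle $\nu$ of $Z$. By
Propositions \ref{prop:euler} and \ref{prop:basin}, there are a
$\varphi^t$-invariant open neighborhood $B$ of $Z$ and an open embedding
$\Phi:B\to\nu$ with $\Phi\circ\varphi^t=L^t\circ\Phi$ for all $t$.

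Let $\mu$ be the invariant volume. Then $\Phi_*(\mu|_B)$ is non-zero, finite,
absolutely continuous and $L^t$-invariant. By Lemma \ref{lem:recurrence},
applied to $L^1$, there exist $z\in Z$ and $t_j\to\infty$ with
\begin{equation}
L^{t_j}v\to v\quad\text{for all } v\in\nu_z.
\label{eq:return}
\end{equation}
In particular, $\varphi^{t_j}(z)\to z$.

Let $\sigma$ be the section of $\nu$ defined by $Y$. By \eqref{eq:weights},
\[
\sigma(\varphi^{t_j}(z))=e^{-2t_j}L^{t_j}\sigma(z).
\]
Passing to the limit and using \eqref{eq:return}, we obtain $\sigma(z)=0$.
This means $Y_z\in\ker A_X$, and so by Lemma \ref{lem:zeros},
\[
H_z=[X,Y]_z=A_XY_z=0.
\]
Thus $\varphi^t$ fixes $z$, and its differential at $z$ is $\exp(-tA_H)$.
By \eqref{eq:atzero} and part (1) of Lemma \ref{lem:algebra}, the trace of
$A_H$ on $\nu_z$ is negative. Hence the determinant of $L^t$ on $\nu_z$ tends
to infinity as $t\to\infty$. This contradicts \eqref{eq:return}.
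\end{proof}


\section{Compact manifolds with an invariant connection}
\label{sec:compact}

On a compact manifold, the elements of $\frg$ that vanish somewhere form a
closed set. It is a familiar idea to degenerate such an element to a
nilpotent one by the adjoint action. Since we allow a radical, we have to
make sure that the limit does not fall into it.

\begin{lem}\label{lem:cone}
Let $\frg$ be as in \eqref{eq:levi}. Let $C\subseteq\frg$ be a closed subset
that is invariant under inner automorphisms and multiplication by positive
scalars. If $C\not\subseteq\frk\ltimes\frr$, then there is an $\sltwo$-triple
$(X,H,Y)$ in $\frg$ with $X\in C$.
\end{lem}
\begin{proof}
Choose $U\in C$ whose component $U_1$ in some simple ideal $\frs_1$ of $\frs$
is non-zero. Fix a restricted root space decomposition of $\frs_1$. Let
$\theta$ be a restricted root of maximal length, and let $H\in\frs_1$ be its
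coroot. Every non-zero element $X$ of the root space of $\theta$ belongs to
an $\sltwo$-triple $(X,H,Y)$ with this $H$, see
\cite[Proposition 6.52]{knapp}. In particular, $\frg$ is the direct sum of
the eigenspaces $\frg(j)$ of $\ad H$ for integer eigenvalues $j$. Put
\[
\frg_{\leq1}=\bigoplus_{j\leq1}\frg(j).
\]
By the Cauchy--Schwarz inequality, $\alpha(H)<2$ for every restricted root
$\alpha\neq\theta$. So $\frs_1$ is the direct sum of $\frs_1\cap\frg_{\leq1}$
and the root space of $\theta$.

The adjoint orbit of $U_1$ spans $\frs_1$, since $\frs_1$ is simple. After
conjugating $U$, we may thus assume that the component $X$ of $U_1$ in the
root space of $\theta$ is non-zero. As $H$ acts trivially on $\frk$, on the
other simple ideals of $\frs$ and on $\frr/\frn$, we have
$U\in X+\frg_{\leq1}+\frn$.

We show by induction that $C$ meets $X+\frg_{\leq1}+\frn^i$ for all $i$.
Suppose that $U=X+U'+U''$ lies in $C$, where $U'\in\frg_{\leq1}$ and
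$U''\in\frn^i$. Let $j\geq2$. By the representation theory of $\sltwo$,
every element of $\frn^i\cap\frg(j)$ has the form
\[
[X,V]=[X+U',V]-[U',V]\quad\text{with } V\in\frn^i\cap\frg(j-2).
\]
The last term is an element of $\frn^i$ whose components have degree less
than $j$. Induction on $j$ therefore gives
\[
\frn^i\subseteq\frg_{\leq1}+[X+U',\frn^i].
\]
Choose $V\in\frn^i$ with $U''-[X+U',V]\in\frg_{\leq1}$. By \eqref{eq:conj},
the element $e^{\ad V}U$ of $C$ lies in $X+\frg_{\leq1}+\frn^{i+1}$.

Since $\frn$ is nilpotent, we arrive at some $U\in C\cap(X+\frg_{\leq1})$. Then
\[
X=\lim_{t\to\infty}e^{-2t}e^{t\ad H}U
\]
belongs to $C$.
\end{proof}

\begin{thmA}
Let $M$ be a compact connected manifold, and let $G$ be a connected Lie
group that acts almost effectively on $M$, preserving an affine connection
and a finite volume. Then:
\begin{enumerate}
\item
$\frg_p\subseteq\frk\ltimes\frr$ for every $p\in M$.
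\item
If $G$ is semisimple without compact factors, the action is locally free.
\end{enumerate}
\end{thmA}
\begin{proof}
The set $C=\bigcup_{p\in M}\frg_p$ is invariant under $\Ad(G)$ and under
scalars, and it is closed because $M$ is compact. By Theorem
\ref{mthm:triple}, no $\sltwo$-triple $(X,H,Y)$ in $\frg$ has $X\in C$. So
$C\subseteq\frk\ltimes\frr$ by Lemma \ref{lem:cone}. This proves (1), and
(2) is the case $\frk\ltimes\frr=0$.
\end{proof}

\begin{cor}\label{cor:topology}
Let $M$ and $G$ be as in Theorem \ref{mthm:affine}. Then $M$ carries
$\dim\frs$ pointwise linearly independent vector fields. In particular, $G$
has a compact Levi factor if $\chi(M)\neq0$, or if $M$ is a sphere $S^n$ with
$n\not\equiv3\pmod 4$.
\end{cor}
\begin{proof}
By Theorem \ref{mthm:affine}, $\frs\cap\frg_p=0$ for all $p\in M$. If
$\frs\neq0$, then $\dim\frs\geq3$. In this case $\chi(M)=0$ by the
Poincar\'e--Hopf theorem, and $M=S^n$ forces $n\equiv3\pmod4$ by Adams
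\cite{adams}.
\end{proof}

\begin{remark}
Compactness was only used to see that $C$ is closed. For a non-compact
manifold with an invariant connection and a finite invariant volume, Theorem
\ref{mthm:triple} still shows that no non-zero nilpotent element of $\frs$
has a zero. We do not know whether all of Theorem \ref{mthm:affine} holds in
that generality.
\end{remark}


\section{Pseudo-Riemannian manifolds of finite volume}
\label{sec:metric}

Let $M$ be a connected manifold with a pseudo-Riemannian metric $\met$ of
finite volume, and let $\nabla$ be its Levi-Civita connection. Let $G$ be a
connected Lie group acting almost effectively by isometries. We can no longer
pass to limits of points. Instead we find the required nilpotent element in
the given stabilizer.

\subsection{Nil-invariance and stabilizers}

The subspace $\frs+\frn$ is an ideal of $\frg$. It is spanned by elements $V$
for which $\ad V$ is nilpotent on $\frg$. Indeed, all elements of $\frn$ and
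all nilpotent elements of $\frs$ have this property. The latter span an ideal
of $\frs$ that meets every simple factor non-trivially, so they span $\frs$.

The following recurrence argument belongs to a line of work by Zimmer
\cite{zimmer}, Adams and Stuck \cite{AS}, and Zeghib \cite{zeghib2}. The
property it yields is called \emph{nil-invariance} in \cite{BG,BGZ1}.

\begin{lem}\label{lem:nilinvariance}
For all $U\in\frg$ and $V\in\frs+\frn$, the function
$\langle[U,V],U\rangle$ vanishes identically on $M$.
\end{lem}
\begin{proof}
By linearity we may assume that $\ad V$ is nilpotent. The flow $\psi^t$ of
$V$ is isometric, so
\[
\langle U,U\rangle_{\psi^t(p)}=\langle e^{t\ad V}U,e^{t\ad V}U\rangle_p
\]
is a polynomial in $t$ for every $p\in M$. If $p$ is recurrent, this
polynomial is bounded along a sequence $t_j\to\infty$, and hence it is
constant. Its derivative at $t=0$ is $2\langle[V,U],U\rangle_p$. Since the
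volume is finite, the recurrent points are dense, and the claim follows by
continuity.
\end{proof}

\begin{lem}\label{lem:quadratic}
If $p\in M$ and $U\in\frg_p$, then $[U,[U,\frs+\frn]]\subseteq\frg_p$.
\end{lem}
\begin{proof}
Let $V\in\frs+\frn$. Differentiate the identity of Lemma
\ref{lem:nilinvariance} in the direction of $v\in T_pM$. Since $U_p=0$ and
$A_U$ is skew-symmetric, we get
\[
0=\langle[U,V]_p,\nabla_vU\rangle=\langle A_U[U,V]_p,v\rangle.
\]
Hence $[U,[U,V]]_p=A_U[U,V]_p=0$.
\end{proof}

\subsection{Nilpotent elements in stabilizers}

\begin{lem}\label{lem:lifting}
Let $\frg$ be as in \eqref{eq:levi}, and let $\frh$ be a subalgebra with
\begin{equation}
[U,[U,\frs+\frn]]\subseteq\frh\quad\text{for all } U\in\frh.
\label{eq:inner}
\end{equation}
If $\frh\not\subseteq\frk\ltimes\frr$, then there is an $\sltwo$-triple
$(X,H,Y)$ in $\frg$ with $X\in\frh$.
\end{lem}
\begin{proof}
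Let $\bar\frh\neq0$ be the image of $\frh$ in
$\frs\cong\frg/(\frk\ltimes\frr)$. We first show that $\bar\frh$ contains a
non-zero nilpotent element. Take $0\neq S\in\bar\frh$, and let
$\frs=\frs'\oplus\frs''$ be the Fitting decomposition, so that $\ad S$ is
nilpotent on $\frs'$ and invertible on $\frs''$. If $\frs''=0$, then $S$ is
nilpotent. Otherwise, \eqref{eq:inner} gives
$\frs''=[S,[S,\frs'']]\subseteq\bar\frh$. Since
$[\frs',\frs'']\subseteq\frs''$, the subalgebra generated by $\frs''$ is a
non-zero ideal of $\frs$. So $\bar\frh$ contains a non-compact simple ideal,
and with it a non-zero nilpotent element.

By the Jacobson--Morozov theorem, there is an $\sltwo$-triple $(X,H,Y)$ in
$\frs$ with $X\in\bar\frh$. Define
\[
\tau:\frg\to\frs+\frn,\qquad \tau(U)=-\tfrac12[U,[U,Y]].
\]
Then $\tau(X)=X$, and $\tau(\frh)\subseteq\frh$ by \eqref{eq:inner}. If
$U\in\frh$ projects to $X$, then so does $\tau(U)$. Hence $\frh$ meets $X+\frn$.

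Condition \eqref{eq:inner} holds for all conjugates of $\frh$ under inner
automorphisms, because $\frs+\frn$ is an ideal. We show that if $\frh$ meets
$X+\frn^i$, then some conjugate of $\frh$ meets $X+\frn^{i+1}$. Consider the
$\frs$-module $N=\frn^i/\frn^{i+1}$ and its non-empty affine subspace
\[
P=\{V+\frn^{i+1}\mid V\in\frn^i,\ X+V\in\frh\}.
\]
For $V\in\frn^i$ we have
\[
\tau(X+V)\equiv X+\Theta V\pmod{\frn^{i+1}},
\quad\text{where }\Theta=\tfrac12(\ad H+\ad X\ad Y).
\]
Thus $\Theta P\subseteq P$. The operator $\Theta$ preserves $[X,N]$ and acts
on $N/[X,N]$ as $\frac12\ad H$. The eigenvalues of $\ad H$ on this quotient
are the lowest weights of the irreducible $\sltwo$-summands of $N$, so they
are non-positive. Hence there is a real polynomial $q$ with $q(1)=1$ and
$q(\Theta)N\subseteq[X,N]$. As $q(1)=1$, the operator $q(\Theta)$ is an
affine combination of powers of $\Theta$, and so it maps $P$ into $P$.
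Therefore $P$ meets $[X,N]$. This means that there are $U\in\frh$ and
$V\in\frn^i$ with $U\equiv X+[X,V]\pmod{\frn^{i+1}}$. By \eqref{eq:conj},
$e^{\ad V}U\in X+\frn^{i+1}$, as required.

By induction, a conjugate of $\frh$ contains $X$. Conjugating the triple back
completes the proof.
\end{proof}

\begin{thmB}
Let $M$ be a connected pseudo-Riemannian manifold of finite volume, and let
$G$ be a connected Lie group that acts almost effectively and isometrically
on $M$. Then:
\begin{enumerate}
\item
$\frg_p\subseteq\frk\ltimes\frr$ for every $p\in M$.
\item
If $G$ is semisimple without compact factors, the action is locally free.
\end{enumerate}
\end{thmB}
\begin{proof}
By Lemma \ref{lem:quadratic}, the subalgebra $\frg_p$ satisfies
\eqref{eq:inner}. If it were not contained in $\frk\ltimes\frr$, then Lemma
\ref{lem:lifting} would give an $\sltwo$-triple $(X,H,Y)$ of complete Killing
fields with $X_p=0$. This contradicts Theorem \ref{mthm:triple}. Again, (2)
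is the case $\frk\ltimes\frr=0$.
\end{proof}

We close with two examples. The first concerns the hypothesis on the volume,
and the second shows that the amenable radical in Theorems \ref{mthm:affine}
and \ref{mthm:metric} can be replaced neither by $\frk$ nor by $\frr$.

\begin{example}
For $n\geq2$, the group $\SL_n(\RR)$ acts transitively on the compact Hopf
manifold $(\RR^n\setminus\{0\})/(v\sim2v)$ and preserves its flat connection.
The stabilizers have dimension $n^2-n-1>0$. So Theorem \ref{mthm:affine}
needs the invariant volume. The linear action of $\SO(n,1)^\circ$ on
Minkowski space fixes the origin, so Theorem \ref{mthm:metric} needs the
volume to be finite.
\end{example}

\begin{example}
Baues, Globke and Zeghib \cite[Section 4]{BGZ2} construct an invariant
pseudo-Riemannian metric on a compact homogeneous space of
\[
G=(\Spin_3\ltimes\RR^3)\times\Spin_6.
\]
The stabilizer is the graph of a homomorphism from $\RR^3$ onto a maximal
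torus of $\Spin_6$. It is not compact, and its Lie algebra intersects both
$\frk$ and $\frr$ trivially.
\end{example}


\begin{thebibliography}{99}

\bibitem{adams}
J.F. Adams,
\emph{Vector fields on spheres},
Ann. of Math. 75 (1962), 603--632.

\bibitem{AS}
S. Adams, G. Stuck,
\emph{The isometry group of a compact Lorentz manifold I},
Invent. Math. 129 (1997), 239--261.

\bibitem{BFM}
U. Bader, C. Frances, K. Melnick,
\emph{An embedding theorem for automorphism groups of Cartan geometries},
Geom. Funct. Anal. 19 (2009), 333--355, arXiv:0709.3844.

\bibitem{BG}
O. Baues, W. Globke,
\emph{Rigidity of compact pseudo-Riemannian homogeneous spaces for solvable Lie groups},
Int. Math. Res. Not. (2018), 3199--3223.

\bibitem{BGZ1}
O. Baues, W. Globke, A. Zeghib,
\emph{Isometry Lie algebras of indefinite homogeneous spaces of finite volume},
Proc. London Math. Soc. 119 (2019), 1115--1148.

\bibitem{BGZ2}
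O. Baues, W. Globke, A. Zeghib,
\emph{Simply connected indefinite homogeneous spaces of finite volume},
arXiv preprint, 2018.

\bibitem{BLM}
H. Bursztyn, H. Lima, E. Meinrenken,
\emph{Splitting theorems for Poisson and related structures},
J. Reine Angew. Math. 754 (2019), 281--312, arXiv:1605.05386.

\bibitem{DG}
G. D'Ambra, M. Gromov,
\emph{Lectures on transformation groups: geometry and dynamics},
Surveys in Differential Geometry 1 (1991), 19--111.

\bibitem{gromov}
M. Gromov,
\emph{Rigid transformations groups},
in: G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours 33,
Hermann, 1988, 65--139.

\bibitem{knapp}
A.W. Knapp,
\emph{Lie Groups Beyond an Introduction},
second edition, Birkh\"auser, 2002.

\bibitem{quiroga}
R. Quiroga-Barranco,
\emph{Local and global rigidity for isometric actions of simple Lie groups on pseudo-Riemannian manifolds},
J. Lie Theory 30 (2020), 565--586, arXiv:2001.01688.

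\bibitem{szaro}
J. Szaro,
\emph{Isotropy of semisimple group actions on manifolds with geometric structure},
Amer. J. Math. 120 (1998), 129--158.

\bibitem{zeghib1}
A. Zeghib,
\emph{On affine actions of Lie groups},
Math. Z. 227 (1998), 245--262.

\bibitem{zeghib2}
A. Zeghib,
\emph{Sur les espaces-temps homog\`enes},
Geom. Topol. Monogr. 1 (1998), 551--576.

\bibitem{zimmer}
R.J. Zimmer,
\emph{On the automorphism group of a compact Lorentz manifold and other geometric manifolds},
Invent. Math. 83 (1986), 411--424.

\end{thebibliography}

\end{document}
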